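\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand\Z{\mathbb{Z}}
\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\eps{\varepsilon}
\DeclareMathOperator{\var}{var}

\begin{document}
\title{Stable generalized complex structures on the six-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $S^6$ carries a generalized complex structure which is symplectic
on the complement of an embedded $4$-torus and changes type transversally along
that torus. The same holds for every connected sum of copies of $S^2\times S^4$
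and $S^3\times S^3$, and each of these manifolds has infinitely many
inequivalent such structures. They are obtained by one equivariant logarithmic
transformation on a symplectic $6$-manifold with a non-Hamiltonian circle action.
\end{abstract}
\maketitle

\section{Introduction}

A generalized complex structure, in the sense of Hitchin \cite{H03} and
Gualtieri \cite{Gua11}, has at each point a \emph{type}, which counts its
complex directions. The type may jump, but its parity is constant on a
connected manifold. In dimension six, complex structures are odd and symplectic
structures are even, so the existence problem has two separate halves.

Every generalized complex manifold is almost complex, so the only sphere in
question beyond $S^2$ is $S^6$. The odd half of the problem for $S^6$ was
settled this year by the construction of complex structures (see \cite{En26},
\cite{Vi26} and the references there). This says nothing about the even half,
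since deformations preserve parity. An even structure on $S^6$ must change
type: constant type $0$ would give a symplectic form, and constant type $2$
would give a rank two subbundle of $TS^6$.

The mildest type change is that of the \emph{stable} structures of Cavalcanti
and Gualtieri \cite{CG18}, which are symplectic outside a smooth submanifold of
codimension two. Our first result settles the even half of the problem within
this class.

\begin{theorem}\label{th1}
The sphere $S^6$ admits an untwisted stable generalized complex structure. Its
type is $2$ along an embedded $4$-torus and $0$ elsewhere.
\end{theorem}

Nothing of the kind is possible for real log symplectic structures, which on a
closed $2n$-manifold force a class $a\in H^2$ with $a^{n-1}\neq0$ \cite{MO14}.

In dimension four, stable structures are known on many connected sums of
standard manifolds (\cite{CG07}, \cite{CG09}, \cite{Tor12}, \cite{CKW}), and
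Cavalcanti and Wensink \cite{CW26} have recently found almost complex manifolds
that have none. In dimension six, $S^1\times S^5$ is stable \cite{CG18} and
further examples come from surgery (\cite{BL09}, \cite{Si23}). To our knowledge
no even structure was known on any homology sphere of dimension greater than
two. Our second result contains Theorem \ref{th1} as the case $p=k=0$.

\begin{theorem}\label{th2}
For all $p,k\geq 0$, the manifold
$M=\#p\,(S^2\times S^4)\,\#\,k\,(S^3\times S^3)$ admits infinitely many
untwisted stable generalized complex structures whose type changing loci are
$4$-tori with pairwise non homotopy equivalent complements. Each of them is
invariant under a circle action.
\end{theorem}

Diffeomorphisms, $B$-transforms and deformations through stable structures all
preserve the complement of the type changing locus up to diffeomorphism. Hence

\begin{corollary}
There are infinitely many deformation classes of stable generalized complex
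structures on $S^6$.
\end{corollary}

The method comes from Baird and Lin \cite[\S6]{BL09}. They extended the surgery
of \cite{CG07} to submanifolds $A\times T^2$ of codimension two, performed it
equivariantly, and studied the result by passing to a quotient, with which the
surgery commutes. Their starting point is the product of $T^2$ with a toric
manifold. We start instead with a symplectic $6$-manifold $X$ carrying a circle
valued moment map whose reduced spaces are elliptic surfaces ($K3$ surfaces
suffice for Theorem \ref{th1}). The orbit space $X/S^1$ is a mapping torus, and
the surgery turns it into an open book. We choose the monodromy so that this
open book is $S^5$. If the fixed point set is a single $2$-sphere, the manifold
upstairs is then $S^6$.

The difficulty is to reconcile this choice of monodromy with the
Duistermaat--Heckman variation of the symplectic class. This is done in
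\S\ref{monodromy}. In \S\ref{action} we build $X$ by closing up a Hamiltonian
cobordism. That technique is due to McDuff \cite{Mc88}, and was applied to $K3$
surfaces by Kotschick \cite{Ko06} and Tolman \cite{To17}. In \S\ref{examples}
we perform the surgery and prove the theorems. Our open books have a precursor
in Mitsumatsu's work \cite{Mi18}, which uses open books of $S^5$ with torus
bundle binding and symplectic pages with periodic ends.

\section{Review of generalized complex geometry}

We follow \cite{Gua11}. Let $H$ be a closed $3$-form on a $2n$-manifold $M$. An
$H$-twisted generalized complex structure is determined by its
\textbf{canonical line bundle} in $\wedge T^*_\C M$, whose local generators
$\rho$ are subject to two conditions.
\begin{itemize}
\item[a)] At each point $\rho=e^{B+i\omega}\wedge\Theta$, where $B,\omega$ are
real $2$-forms, $\Theta$ is a decomposable complex $l$-form and
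$\Theta\wedge\overline\Theta\wedge\omega^{n-l}\neq0$. The number $l$ is the
\textbf{type}.
\item[b)] The annihilator of $\rho$ in $T_\C M\oplus T_\C^*M$ is closed under
the $H$-twisted Courant bracket.
\end{itemize}
Given a), it is enough to check b) on a dense set. Where the type is zero,
$\rho$ is a multiple of $e^{B+i\omega}$, and b) says that $d\omega=0$ and
$dB=H$. Multiplying $\rho$ by $e^{B'}$, for a real $2$-form $B'$, is called a
$B$-\textbf{transform}. It preserves the type and replaces $H$ by $H+dB'$. Thus
an exact twisting can be removed.

\begin{definition}[\cite{CG18}]
The structure is \textbf{stable} if the degree zero component of each local
generator $\rho$ is transverse to $0\in\C$. The zero set of these components is
the \textbf{type changing locus}.
\end{definition}

\begin{example}\label{model}
Let $\eta,\eta'$ be constant real $1$-forms and $\sigma$ a constant real
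$2$-form on $T^4$, with $\eta\wedge\eta'\wedge\sigma\ne0$. On $\C\times T^4$ put
\[\rho=\big(2\pi z+dz\wedge(\eta+i\eta')\big)\wedge e^{i\sigma}.\]
Along $z=0$ condition a) holds with $l=2$. Elsewhere write $z=e^{2\pi(s+iu)}$.
Then $\rho=2\pi z\,e^{B+i\omega}$, where
\begin{equation}\label{Bomega}
B=ds\wedge\eta-du\wedge\eta',\qquad \omega=ds\wedge\eta'+du\wedge\eta+\sigma .
\end{equation}
Both forms are closed and $\omega$ is nondegenerate. So $\rho$ defines an
untwisted stable structure with type changing locus $\{0\}\times T^4$.
\end{example}

\section{Review of Milnor fibres and open books}

Homology has integer coefficients unless stated otherwise. We write $E_8$ for
the negative definite even unimodular lattice of rank $8$, and $U$ for the
hyperbolic plane. A \textbf{root} of a lattice is a vector of square $-2$ which
pairs to $1$ with some vector.

\subsection{Lagrangian surfaces in Milnor fibres}

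For $m\geq7$ let $W_m$ be the Milnor fibre of $y^2-x^3-t^m$, regarded as a
Liouville domain. Liouville deformations induce symplectomorphisms of the
completions, and the negative Liouville flow carries any compact subset of the
completion into the domain. So a finite configuration of closed Lagrangian
surfaces in one model of $W_m$ can be found in every other model.

One model is obtained by replacing $y^2-x^3$ with a Morsification and
projecting to $t$. It is an exact Lefschetz fibration over the disc, whose
fibre is a torus with one boundary component. Its $2m$ vanishing cycles are
$a,b,a,b,\dots,a,b$, where $a$ and $b$ are curves meeting transversally in one
point. In particular $W_m$ contains $r$ disjoint copies of $W_7$ when
$7r\leq m$. Recall also that $H_2(W_7)\cong E_8\oplus 2U$.

The following is a special case of Ebeling's theorem, whose only exceptions in
complex dimension two are among the hyperbolic singularities $T_{p,q,r}$.

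\begin{theorem}[\cite{Eb84}]\label{ebeling}
For $m\geq7$, every root of $H_2(W_m)$ is the class of a vanishing cycle of the
singularity $y^2-x^3-t^m$.
\end{theorem}

Thus every root $S$ is represented by a Lagrangian sphere. The Dehn twist
$\tau_S$ about such a sphere is a compactly supported symplectomorphism
\cite[\S16]{Se08}, acting on homology by $w\mapsto w+(w\cdot S)S$.

\begin{lemma}\label{surfaces}
For every $k\geq0$, $W_7$ contains a closed connected oriented Lagrangian
surface of genus $k$ whose class is primitive and has square $2k-2$.
\end{lemma}

\begin{proof}
Take the base point of the Lefschetz fibration in the interior of the disc. Let
$C$ be an embedded loop through it which encloses the first twelve vanishing
paths and leaves the last two outside. The monodromy around $C$ is
$(\tau_a\tau_b)^6$, which is isotopic to the twist about the boundary of the
fibre. It takes $a$ to an isotopic exact curve, hence to a Hamiltonian isotopic
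one. The twelfth and fourteenth paths form an arc which crosses $C$ once, at the
base point, and both have vanishing cycle $b$.

As in the construction of matching cycles \cite[\S16g]{Se08}, deform the
symplectic connection along $C$ and along the arc, away from the base point, so
that these Hamiltonian isotopies become equalities. Then $a$ sweeps out a
Lagrangian torus $T$ over $C$, and $b$ sweeps out a Lagrangian sphere $S$ over
the arc. They meet transversally in one point.

In a Weinstein neighborhood of $T$ take $k$ disjoint Lagrangian copies of $T$,
each meeting $S$ once, and remove the $k$ intersection points by Lagrangian
surgery \cite{Po91}. The result $\Sigma$ is the connected sum of a sphere and
$k$ tori. Since $\Sigma\cdot T=\pm1$, its class is primitive. Since it is
Lagrangian, $\Sigma^2=-\chi(\Sigma)=2k-2$.
\end{proof}

\subsection{Open books}

Let $P$ be a compact, oriented, simply connected $4$-manifold with connected
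nonempty boundary. Then $H_2(P)$ is free, and intersection identifies
$H_2(P,\partial P)$ with $H_2(P)^*$. A diffeomorphism $h$ of $P$ which is the
identity near $\partial P$ has a \textbf{variation}
\[\var h:H_2(P,\partial P)\to H_2(P),\qquad [w]\mapsto[h(w)-w].\]
The \textbf{open book} $Y$ of $h$ is the mapping torus of $h$ with
$\partial P\times D^2$ glued in. It is simply connected. Since
$H_i(Y,P)\cong H_{i-1}(P,\partial P)$, the sequence of the pair gives
$H_2(Y)\cong\operatorname{coker}(\var h)$. So $Y$ is a homotopy $5$-sphere when
$\var h$ is an isomorphism.

\begin{lemma}\label{triangular}
Suppose that $H_2(P)=G_1\oplus\dots\oplus G_l$ as a group and that
$h=h_1\cdots h_l$, where $\var h_i$ is the restriction $H_2(P)^*\to G_i^*$
followed by an isomorphism $V_i:G_i^*\to G_i$. Then $\var h$ is an isomorphism.
\end{lemma}

\begin{proof}
We have $(\var h)(w)=\sum g_i$, where $g_i=(\var h_i)(h_{i+1}\cdots h_lw)\in G_i$.
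Thus
\[g_i=V_i\big((w+g_{i+1}+\dots+g_l)|_{G_i}\big).\]
For any prescribed $g_1,\dots,g_l$, these equations have a unique solution for
the restrictions $w|_{G_i}$, and hence for $w$.
\end{proof}

A Dehn twist has $(\var\tau_S)(w)=(w\cdot S)S$, so it satisfies the hypothesis
with $G_i=\Z S$.

\section{Constraints on the monodromy}\label{monodromy}

We begin with the algebra. For a root $S$ we also write $\tau_S$ for the
reflection in $S$.

\begin{lemma}\label{lattice}
Let $\Sigma\in L=E_8\oplus2U$ be primitive with $\Sigma^2=2k-2$, $k\geq0$.
There are a basis $S_1,\dots,S_{12}$ of $L$ consisting of roots, and vectors
$e\in L$ and $v\in L\otimes\R$, such that $c=\tau_{S_1}\cdots\tau_{S_{12}}$
satisfies
\[ce-e=\Sigma,\qquad cv-v=-ce,\qquad v\cdot\Sigma=2 .\]
\end{lemma}

\begin{proof}
The isometries of $L$ act transitively on the primitive vectors of a given
square \cite{W62}, so it is enough to treat one such vector. Let $f,f'$ and
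$g,g'$ be standard bases of the two copies of $U$, and let $\alpha\in E_8$ be a
root. There are four mutually orthogonal roots of $E_8$ orthogonal to $\alpha$.
By the four squares theorem, some $\nu\in E_8$ has $\nu\cdot\alpha=0$ and
$\nu^2=-2k$. Put
\[e=f+f',\qquad S_1=(1-k)f-f'+(k+2)g'+\nu,\qquad S_2=f+g+\alpha .\]
Let $S_3,\dots,S_{12}$ be $g+\alpha$, $g'+\alpha$ and the simple roots of
$E_8$. These ten vectors form a basis of $\langle f,f'\rangle^\perp$, so the
twelve form a basis of $L$. Each has square $-2$, and is a root because $L$ is
unimodular. We have
\[e\cdot S_1=-k,\qquad e\cdot S_2=1,\qquad S_1\cdot S_2=k+1,\qquad
e\cdot S_i=0\quad(i\geq3).\]
Hence $ce=\tau_{S_1}(e+S_2)=e+S_1+S_2$. The vector $\Sigma=S_1+S_2$ has square
$2k-2$, and it is primitive because its $f'$ coefficient is $-1$.

If $cw=w$, then the coefficients of the $S_i$ in $cw-w$ all vanish. By the
formula in the proof of Lemma \ref{triangular}, $w\cdot S_i=0$ for all $i$, so
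$w=0$. We can therefore solve $c^{-1}v-v=e$ in $L\otimes\R$. Then $cv-v=-ce$ and
\begin{equation}\label{area}
v\cdot\Sigma=v\cdot(ce-e)=(c^{-1}v-v)\cdot e=e^2=2. \qedhere
\end{equation}
\end{proof}

Now fix $p,k\geq0$, put $r=p+1$, and let $n\geq2r$. Let $K$ be the smooth
projective elliptic surface with Weierstrass equation $y^2=x^3+t^{6n}+1$. It is
simply connected, with $b_2=12n-2$ and signature $-8n$, and all of its fibres
are irreducible. Let $O$ be the zero section and $F$ the fibre over $t=\infty$,
which is smooth. The divisor $O+(n+1)F$ is ample, and we let $\omega_0$ be a
K\"ahler curvature form of its line bundle. The complement $K\setminus(O\cup F)$
is the affine surface given by the same equation. With the form $\omega_0$ it is
exhausted by models of $W_{6n}$, because the Liouville deformation class of an
affine variety does not depend on the compactification (see \cite{SS05}).

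Let $N=F\times D^2$ be a closed tubular neighborhood of $F$ on which $\omega_0$
is a product form. It will be taken small enough to miss the finitely many
Lagrangian surfaces and supports of Dehn twists used below. Choose coordinates
$y_1,y_2\in\R/\Z$ on $F$ in which the area form is constant. Let $P$ be the
closure of $K\setminus N$, and let $R_i\subset\partial P$ be the product of the
$y_i$-circle with $\partial D^2$. Finally, let $\kappa$ be the diffeomorphism of
$P$, supported in a collar of $\partial P$, which rotates $y_1$ through one full
turn as the collar is crossed.

\begin{proposition}\label{data}
There are disjoint closed connected oriented Lagrangian surfaces
$\Sigma_1,\dots,\Sigma_r$ in the interior of $P$, of genera $k,0,\dots,0$, a
symplectomorphism $\psi$ of $(K,\omega_0)$ supported in the interior of $P$, and
classes $e_j\in H_2(P)$, $v_j\in H_2(P;\R)$, with the following properties.
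\begin{itemize}
\item[(a)] $P$ is simply connected, and $\var(\psi\kappa^{\pm1})$ is an
isomorphism for either sign.
\item[(b)] $\psi_*e_j-e_j=[\Sigma_j]$, \ $\psi_*v_j-v_j=-\psi_*e_j$, \ and \
$v_j\cdot\Sigma_j=2$.
\item[(c)] The classes $e_j$, $\psi_*e_j$ and $v_j$ are orthogonal to
$\Sigma_i$ for $i\neq j$.
\item[(d)] The eigenspace of $\psi_*$ on $H_2(P;\C)$ for
$\zeta=e^{2\pi i/30}$ has dimension at least $n-r-1$.
\end{itemize}
\end{proposition}

\begin{proof}
The manifold $K\setminus F\simeq P$ is the union of the affine surface and the
curve $O\setminus F\cong\C$. So $P$ is simply connected, and there is an exact
sequence
\[0\to H_2(W_{6n})\to H_2(P)\xrightarrow{\ \cdot O\ }\Z\to0 .\]
Thus $H_2(P)=H_2(W_{6n})\oplus\Z F$, where $F$ is pushed into $\partial P$, and
$R_1,R_2\in H_2(W_{6n})$. Since $H_3(P,\partial P)=0$, the radical of the
intersection form of $P$ is $H_2(\partial P)$, with basis $F,R_1,R_2$. The
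quotient of $H_2(W_{6n})$ by $\langle R_1,R_2\rangle$ is
$\langle F,O\rangle^\perp\subset H_2(K)$. This lattice is even and unimodular,
of rank $12n-4$ and signature $-8n$.

Since $7r\leq6n$, we can choose $r$ disjoint copies of $W_7$ in $W_{6n}$. In
the $j$-th copy choose $\Sigma_j$ by Lemma \ref{surfaces}. The homology lattices
$L_1,\dots,L_r$ of these copies are unimodular and mutually orthogonal. So there
is an orthogonal decomposition
\[H_2(W_{6n})=L_1\oplus\dots\oplus L_r\oplus L_0\oplus\Z R_1\oplus\Z R_2,\]
and $L_0\cong(n-r)E_8\oplus(2n-2r-2)U$ by the classification of even unimodular
lattices.

We make a list of roots as follows. For each $j\geq 1$ take, in order, the
basis of $L_j$ which Lemma \ref{lattice} provides for $[\Sigma_j]$, and let
$e_j,v_j$ be the accompanying vectors. Next take the simple roots of each
summand $E_8$ of $L_0$. Fix a simple root $\alpha$ of the first of these
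summands, and take $w+\alpha$ as $w$ runs through standard bases of the summands
$U$ of $L_0$. Finally take $R_2+\alpha$. Together with $R_1$ and $F$, the list
is a basis of $H_2(P)$.

Represent each root in the list by a Lagrangian sphere, using Theorem
\ref{ebeling}, and let $\psi$ be the product of the Dehn twists in the order of
the list. On $L_j$, $j\geq1$, the map $\psi_*$ is the isometry $c$ of Lemma
\ref{lattice}, which proves (b) and (c). On each summand $E_8$ of $L_0$ other
than the first, it is a Coxeter element and so has the eigenvalue $\zeta$. This
proves (d).

The variation of $\kappa^{\pm1}$ sends a relative cycle $w$ to the class swept
out by rotating $\partial w$ along $y_1$. In $H_1(\partial P)$, the coefficients
of $\partial D^2$ and of the $y_2$-circle in $\partial w$ are $\pm w\cdot F$ and
$\pm w\cdot R_1$. Hence
\[(\var\kappa^{\pm1})(w)=\pm(w\cdot F)R_1\pm(w\cdot R_1)F.\]
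Now (a) follows from Lemma \ref{triangular}, with one summand $\Z S$ for each
root in the list and the last summand equal to $\Z R_1\oplus\Z F$.
\end{proof}

\section{A circle action with one critical level}\label{action}

We keep the data of Proposition \ref{data} and put
$\Sigma=\Sigma_1\cup\dots\cup\Sigma_r$. The circle is $S^1=\R/\Z$, and $\xi$
denotes the vector field generating a circle action.

We will use the following standard fact. Let $Q\to K$ be a principal circle
bundle, $I$ an interval with coordinate $\mu$, and $\Lambda$ an invariant
$1$-form on $Q\times I$ with $\Lambda(\xi)=\mu$. For a closed $2$-form $\omega$
on $K$, the form $\omega+d\Lambda$ has contraction $-d\mu$ with $\xi$. (We omit
pullbacks from $K$ in the notation.) Its restriction to each level descends to a
\textbf{reduced form} on $K$, and it is symplectic if and only if all the
reduced forms are.

\begin{proposition}\label{X}
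There is a closed symplectic $6$-manifold $X$ with a symplectic circle action
such that
\begin{itemize}
\item[(a)] $X/S^1$ is the mapping torus of $\psi:K\to K$;
\item[(b)] the fixed point set is a copy of $\Sigma$ lying over one fibre of the
mapping torus, its normal weights are $(1,-1)$, and its complement is a smooth
principal bundle;
\item[(c)] the part of $X$ over $N\times S^1$ is $N\times S^1\times S^1$, with
the form $\omega_0+\eps\,d\theta\wedge d\varphi$ for some $\eps>0$ and with
$\xi=\partial/\partial\varphi$.
\end{itemize}
\end{proposition}

\begin{proof}
Identify $H_2(P)$ with $H^2(K,N)$ by duality, and put
\[v=\sum v_j,\qquad e_-=-\sum e_j,\qquad e_+=\psi_*e_- .\]
By Proposition \ref{data},
\begin{equation}\label{classes}
e_--e_+=[\Sigma],\qquad\psi_*v-v=e_+,\qquad v\cdot\Sigma_j>0 .
\end{equation}

\emph{Step 1: making $\Sigma$ symplectic.} Represent $v$ by a closed form
$\beta$ supported in the interior of $P$. As in \cite{Go95}, after adding an
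exact form supported near $\Sigma$ we may assume that $\beta$ is a positive area
form on $\Sigma$. Put $\omega=\omega_0+\eps\beta$, so that
$\psi_*\omega=\omega_0+\eps\psi_*\beta$. Fix $\eps>0$ so small that every convex
combination of $\omega$ and $\psi_*\omega$ is nondegenerate. The surface
$\Sigma$ is symplectic for $\omega$.

\emph{Step 2: the critical level.} Give $\Sigma$ and its symplectic normal
bundle complex structures compatible with $\omega$, and make the normal bundle
holomorphic. A small closed tubular neighborhood $V$ of $\Sigma$ then has a
complex structure tamed by $\omega$. The divisor $\Sigma$ defines a complex line
bundle $\mathcal O(\Sigma)$ on $K$ with a section $s_\Sigma$ vanishing
transversally along $\Sigma$, both holomorphic over $V$. We trivialize this
bundle over $N$ by $s_\Sigma$.

Let $\mathcal L_+$ be a line bundle trivialized over $N$, with relative Chern
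class $-e_+$. It can be made holomorphic over $V$, because $V$ retracts
holomorphically to $\Sigma$. Put
$\mathcal L_-=\mathcal L_+^{-1}\otimes\mathcal O(\Sigma)$. Its relative Chern
class is $e_-$, by \eqref{classes}. Choose Hermitian metrics and unitary
connections on $\mathcal L_\pm$, trivial over $N$. Define
\[Z=\{(z_+,z_-)\in\mathcal L_+\oplus\mathcal L_-\;:\;z_+z_-=s_\Sigma\},\]
with projection $q:Z\to K$. This is a smooth $6$-manifold. The circle acts on it
with weights $(1,-1)$, freely outside the fixed point set
$\{z_+=z_-=0\}\cong\Sigma$. Put
\[\lambda=\tfrac12\operatorname{Im}(\bar z_+\nabla z_++\bar z_-\nabla z_-),
\qquad \mu_0=\lambda(\xi)=\pi(|z_+|^2-|z_-|^2).\]
The map $(q,\mu_0)$ is proper and identifies $Z/S^1$ with $K\times\R$. On each
fibre of $\mathcal L_+\oplus\mathcal L_-$, the form $d\lambda$ is the standard
K\"ahler form.

We claim that $\omega+\delta\,d\lambda$ is symplectic on the compact set
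$|\mu_0|\leq2$ for all small $\delta>0$. The argument is that of Thurston and
Gompf \cite{Go05}. Over $V$, the manifold $Z$ has a complex structure $J$ for
which $q$ is holomorphic. Thus $q^*\omega(w,Jw)\geq0$, with equality only if
$dq(w)=0$, and for such $w\neq0$ we have $d\lambda(w,Jw)>0$. By compactness,
$\omega+\delta\,d\lambda$ tames $J$ for small $\delta$. Over the closure of
$K\setminus V$, the map $q$ is a submersion and $d\lambda$ is an area form on its
fibres. There the cube of our form is
$3\delta\,\omega^2\wedge d\lambda+O(\delta^2)$, and the leading term is nowhere
zero. This proves the claim.

\emph{Step 3: closing up.} Let $Q_+$ and $Q_-$ be the unit circle bundles of
$\mathcal L_+$ and $\mathcal L_-^{-1}$. The directions of $z_+$ and of
$z_-^{-1}$ give equivariant diffeomorphisms
\[\{\mu_0>0\}\cong Q_+\times(0,\infty),\qquad
\{\mu_0<0\}\cong Q_-\times(-\infty,0).\]
The forms $\alpha_\pm=\pm\lambda|_{\mu_0=\pm1}$ are connection forms on $Q_\pm$,
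equal to $d\varphi$ over $N$. The class of the differential of a connection form
is minus the Chern class, so $[d\alpha_\pm]=e_\pm$ in $H^2(K,N;\R)$.

Since $\psi_*e_-=e_+$ integrally, $\psi$ lifts to a bundle isomorphism
$\hat\psi:Q_-\to Q_+$ which is the identity over $N$. By \eqref{classes} there
is also a connection form $\alpha$ on $Q_+$, equal to $d\varphi$ over $N$, with
$d\alpha=\psi_*\beta-\beta$. Hence $\psi_*\omega=\omega+\eps\,d\alpha$.

Choose $\delta<\eps/4$ so small that the claim in Step 2 holds, and that every
convex combination of
\begin{equation}\label{ends}
\omega+\delta\,d\alpha_+\qquad\text{and}\qquad\psi_*(\omega-\delta\,d\alpha_-)
\end{equation}
is nondegenerate. This is possible by the choice of $\eps$. Put
$\mu=\delta\mu_0$. Let $X$ be the quotient of $\{|\mu|<\eps\}\subset Z$ by the
identification
\[\Psi:Q_-\times(-\eps,0)\to Q_+\times(0,\eps),\qquad
\Psi(w,\mu)=(\hat\psi w,\mu+\eps).\]
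This is a closed manifold with a circle action satisfying (a) and (b).

On $|\mu|\leq\delta$ we use the form $\omega+\delta\,d\lambda$. The rest of $X$
is $Q_+\times[\delta,\eps-\delta]$. Near its two ends the form to be matched is
$\omega+d\Lambda_1$ and $\omega+d\Lambda_2$ respectively, where
\[\Lambda_1=\delta\lambda,\qquad\Lambda_2=\eps\alpha+\Psi_*(\delta\lambda).\]
Both satisfy $\Lambda_i(\xi)=\mu$. Let $\Lambda_0$ be the $1$-form which
interpolates linearly in $\mu$ between their restrictions to the two end levels,
namely $\delta\alpha_+$ and $\eps\alpha-\delta\hat\psi_*\alpha_-$. Then
$\Lambda_0(\xi)=\mu$, and the reduced forms of $\omega+d\Lambda_0$ are the convex
combinations of the forms \eqref{ends}.

Patch $\Lambda_0$ to $\Lambda_1$ and $\Lambda_2$ by a partition of unity in
$\mu$, on two short intervals at the ends, and call the result $\Lambda$. On
these intervals the reduced forms of $\omega+d\Lambda$ are as close as we like
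to the forms \eqref{ends}. Therefore $\omega+d\Lambda$ is symplectic, and we
obtain an invariant symplectic form on $X$. Over $N$ all the $1$-forms
$\delta\lambda,\Lambda_0,\Lambda_2$ equal $\mu\,d\varphi$. So (c) holds with
$\theta=\mu/\eps$.
\end{proof}

\begin{remark}
By \eqref{area}, the fixed surface $\Sigma_j$ has area $\eps\,e_j^2$. Thus we
need classes of positive square in the complement of a fibre. For this reason a
rational elliptic surface cannot serve as $K$.
\end{remark}

\section{New examples of stable generalized complex manifolds}\label{examples}

\subsection{The logarithmic transformation}

We apply the surgery of \cite{CG07} and \cite[\S6]{BL09} to the symplectic
$4$-torus $F\times\{0\}\times S^1\times S^1\subset X$. The choice of the circle
to be collapsed matters, so we give the details. Introduce the coordinates
\[u=\theta,\qquad u_1=y_1-\theta,\qquad u_2=y_2,\qquad u_3=\varphi,\]
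so that $\partial/\partial u=\partial/\partial\theta+\partial/\partial y_1$. The
constant symplectic form of the torus can be written $du\wedge\eta+\sigma$,
where $\eta$ and $\sigma$ involve only $du_1,du_2,du_3$ and
$\eta\wedge\sigma\neq0$. On $D^2\setminus\{0\}$ write the area form as
$ds\wedge du_0$, where $s\in(0,s_0]$ is the enclosed area and $u_0\in\R/\Z$ is
the angle.

On the punctured neighborhood of the torus, the symplectic form of $X$ is now
the form $\omega$ of \eqref{Bomega}, with $\eta'=du_0$. Remove the torus from
$X$ and glue in
\[\{|z|<e^{2\pi s_0}\}\times T^4,\qquad T^4\ni(u_0,u_1,u_2,u_3),\]
by $z=e^{2\pi(s+iu)}$. We obtain a closed manifold $M$. The circle action
extends freely over the new piece, by translation of $u_3$. Let
$D=\{0\}\times T^4\subset M$ and $Y=M/S^1$.

\begin{lemma}\label{quotient}
The orbit space $Y$ is a homotopy $5$-sphere, and the surfaces
$\Sigma_j\subset Y$ have pairwise linking number zero.
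\end{lemma}

\begin{proof}
The surgery commutes with passing to the orbit space. So $Y$ is obtained from
the mapping torus of $\psi|_P$ by gluing in $D^2\times T^3$ in such a way that
the orbits of $\partial/\partial\theta+\partial/\partial y_1$ bound discs.
Untwisting the collar is an isotopy from $\kappa^{\pm1}$ to the identity, during
which $\partial P$ rotates once along $y_1$. For the appropriate sign, it
identifies the mapping torus of $\psi\kappa^{\pm1}$ with that of $\psi$ and
carries the $\theta$-circles of the boundary to these orbits. Hence $Y$ is the
open book of $\psi\kappa^{\pm1}$. It is a homotopy sphere by Proposition
\ref{data}(a).

In its page, $\Sigma_j$ is homologous to $\psi_*e_j-e_j$. So it bounds a
$3$-chain made of a chain in that page and the trace of $e_j$ moving once around
the open book. For $i\neq j$, push $\Sigma_i$ into a neighboring page. Its
intersection number with this chain is $\pm e_j\cdot\Sigma_i$ or
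$\pm\psi_*e_j\cdot\Sigma_i$, which is zero by Proposition \ref{data}(c).
\end{proof}

\begin{proposition}\label{stable}
The manifold $M$ has an invariant untwisted stable generalized complex structure
with type changing locus $D$.
\end{proposition}

\begin{proof}
Let $B$ be as in \eqref{Bomega}, and let $\chi(s)$ be a smooth function equal to
$1$ for $s\leq s_0/3$ and to $0$ for $s\geq2s_0/3$. If $\omega_X$ is the
symplectic form of $X$, then $e^{\chi B+i\omega_X}$ defines a structure of type
zero on the complement of the torus in $X$. For $s<s_0/3$ it spans the same line
as the form $\rho$ of Example \ref{model}. The two therefore glue to an
invariant stable structure on $M$ with type changing locus $D$, twisted by
\[H=d(\chi B)=-\chi'(s)\,ds\wedge du\wedge du_0 .\]
This form is the pullback of a closed form on $Y$ supported away from $\Sigma$.
Since $H^3(Y;\R)=0$, it is exact. By averaging it has an invariant primitive,
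and a $B$-transform removes the twisting.
\end{proof}

\subsection{The diffeomorphism type}

\begin{proposition}\label{type}
The manifold $M$ is diffeomorphic to
$\#p\,(S^2\times S^4)\,\#\,k\,(S^3\times S^3)$.
\end{proposition}

\begin{proof}
By Wall's theorem \cite{W66}, a closed simply connected spin $6$-manifold with
torsion free homology is determined up to diffeomorphism by $b_3$, the group
$H^2$ with its cubic form, and $p_1$. We compute these invariants.

The complement $M\setminus\Sigma$ is a principal circle bundle over
$Y\setminus\Sigma$, which is simply connected because $\Sigma$ has codimension
three. The orbits near $\Sigma$ are contractible, so $M$ is simply connected.
The Smith--Gysin sequence \cite[Ch.~III]{Br72} reads
\begin{equation}\label{gysin}
H^{i-2}(Y,\Sigma)\to H^i(Y)\to H^i(M)\to H^{i-1}(Y,\Sigma)\to H^{i+1}(Y).
\end{equation}
It gives $H^2(M)\cong\widetilde H^0(\Sigma)=\Z^p$ and
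$H^3(M)\cong H^1(\Sigma)=\Z^{2k}$. By duality the homology of $M$ is torsion
free. If $p=0$, this already proves the proposition.

In general, the tangent bundle of $M\setminus\Sigma$ is stably the pullback of
$TY$, so $w_2(M)$ and $p_1(M)$ vanish on $M\setminus\Sigma$. Since $\Sigma$ has
codimension four in $M$, restriction to $M\setminus\Sigma$ is an isomorphism on
$H^2$ with any coefficients. Hence $M$ is spin.

Let $x_1,\dots,x_r$ be the basis of $H^2(Y\setminus\Sigma)$ given by linking
numbers with the $\Sigma_j$. Over a meridian sphere of $\Sigma_j$ the circle
bundle is the Hopf bundle, so its Euler class is $\sum\pm x_j$. By the Gysin
sequence, $H^2(M)$ is generated by the pullbacks of the $x_j$, with the relation
$\sum\pm x_j=0$. In particular any $r-1$ of them generate.

For $i\neq j$, the class $x_i$ extends over a tubular neighborhood of
$\Sigma_j$ in $Y$, and it vanishes there by Lemma \ref{quotient}. This has two
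consequences. First, $\Sigma_j$ pairs to zero with $H^2(M)$, so it is null
homologous in $M$. The kernel of $H^4(M)\to H^4(M\setminus\Sigma)$ is spanned by
the duals of the $\Sigma_j$, so this map is injective, and $p_1(M)=0$. Second,
for $i\ne j$ the product $x_ix_j$ vanishes on the boundary of a tubular
neighborhood of $\Sigma$. By Mayer--Vietoris it is zero in
$H^4(Y\setminus\Sigma)$. The relation $\sum\pm x_j=0$ then shows that $x_i^2$
also vanishes on $M\setminus\Sigma$. By injectivity, all products of degree two
classes vanish on $M$.

Thus $M$ has the same invariants as the stated connected sum.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}]
Take $p=k=0$ and $n=2$ in Propositions \ref{stable} and \ref{type}.
\end{proof}

\subsection{Inequivalent structures}

\begin{proof}[Proof of Theorem \ref{th2}]
Propositions \ref{stable} and \ref{type} give one structure for each $n\geq2r$.
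It remains to distinguish the complements $M^\circ=M\setminus D$.

The orbit space $Y^\circ=M^\circ/S^1$ is homotopy equivalent to the mapping
torus of $\psi|_P$. Since $P$ is simply connected and the orbits are
contractible, $\pi_1(M^\circ)=\pi_1(Y^\circ)=\Z$. Let $\C_\zeta$ be the local
system on which a generator acts by $\zeta=e^{2\pi i/30}$. The sequence
\eqref{gysin} comes from the Leray spectral sequence of the orbit map, so it
also holds for $M^\circ\to Y^\circ$ with these coefficients. Since
$H^0(Y^\circ,\Sigma;\C_\zeta)=0$, the map
\[H^2(Y^\circ;\C_\zeta)\to H^2(M^\circ;\C_\zeta)\]
is injective. By the Wang sequence, its domain is the eigenspace of $\psi^*$ on
$H^2(P;\C)$ for $\zeta$ or for $\bar\zeta$. These have the same dimension, so
Proposition \ref{data}(d) gives
\[\dim H^2(M^\circ;\C_\zeta)\geq n-r-1\]
for either choice of generator. The left side is finite for each $n$, because
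$M^\circ$ has the homotopy type of a compact manifold with boundary. Hence the
complements fall into infinitely many homotopy types.
\end{proof}

\end{document}
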